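# Slow motion and coalescence of aggregates for parabolic-parabolic equations of Patlak-Keller-Segel type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional parabolic-parabolic Patlak-Keller-Segel system in which cells release their chemical through a Gaussian kernel of small width $\epsilon$. We prove that aggregates of supercritical mass move on the time scale $\log(1/\epsilon)$ according to an explicit system of ordinary differential equations, and that they merge when they meet. The convergence holds through all collisions, including multiple and simultaneous ones, and requires only leading-order information on the initial free energy. We also treat arbitrary initial data. At most times on the slow scale, either the density is bounded in $L^2$ or all the mass lies in finitely many clusters of mass at least $8\pi$. In the second case the law of motion holds from then on, unless some cluster has mass exactly $8\pi$.

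## 1 Introduction

On the torus $\mathbb T=\mathbb R^2/2\pi\mathbb Z^2$, let the cell density $u$ and the chemical concentration $h$ solve

$$
\partial_tu=\Delta u-\nabla\cdot\big(u\nabla(h-V)\big),\qquad \tau\,\partial_th=\Delta h-\alpha h+g_\epsilon*u .\tag{1.1}
$$

Here $\tau,\alpha>0$, the potential $V$ is smooth, and $g_\epsilon$ is the kernel of $e^{\epsilon^2\Delta}$. The mass $M=\int u$ is conserved. Up to normalization, (1.1) is the periodic form of the model of Budhiraja and Fan [3] with a Gaussian dispersal kernel. For $\epsilon=0$ it is the classical Patlak-Keller-Segel (PKS) system.

Budhiraja and Fan proved uniform in time propagation of chaos when a convex confinement dominates the attraction. That hypothesis fails as $\epsilon\to0$. As a motivation they describe simulations, such as those of [7], which display two time scales: cells first gather quickly into dense groups, and the groups then merge slowly. The purpose of this paper is to derive the slow stage from (1.1).

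Put $L=\log(1/\epsilon)$ and let $G$ be the Green function of $\alpha-\Delta$. We show that in the slow time $s=t/L$, aggregates with masses $m_i>8\pi$ and positions $a_i$ obey

$$
\frac{\tau m_i}{4\pi}\,\frac{da_i}{ds}=\sum_{i'\ne i}m_{i'}\nabla G(a_i-a_{i'})-\nabla V(a_i),\tag{1.2}
$$

and that colliding aggregates fuse and add their masses. The left side is a drag. A mass $m$ of radius $\epsilon$ with velocity $U$ leaves its own chemical behind, and so feels a gradient close to $-\tau mLU/4\pi$.

### 1.1 Existing results and some challenges

For parabolic-elliptic models ($\tau=0$), Velázquez [19] formally derived a dynamics of point masses, and measure solutions were constructed in [6, 15]. There the points move at speeds of order one and feel no such drag. For $\tau>0$, the particle approximation of the classical system in [8] requires a small sensitivity. The recent extension [12] of [3] again requires strong confinement. The slowing of a single cell by its own signal is known in physics [9]. We know of no earlier rigorous law of motion for aggregates in two dimensions with $\tau>0$.

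The closest analogue is the motion of Ginzburg-Landau vortices on a logarithmic time scale. See [11, 14], and [1, 18] for collisions. Vortex degrees are integers, whereas aggregate masses vary continuously, and this causes two difficulties.

First, an aggregate of mass $m$ has free energy close to $-L\,\Gamma(m)$, where

$$\Gamma(m)=\frac{m(m-8\pi)}{4\pi}.$$

The energy that drives (1.2) is of order one. A transfer of mass $1/L$ therefore matters as much as the whole motion. Moreover, $\Gamma$ is convex, so a transfer from a light aggregate to a heavy one lowers the energy.

Second, a collision releases energy of order $L$. This is enough in principle to tear an aggregate apart or to eject a fragment.

### 1.2 Contributions of this work

1. Theorem 3.1 proves convergence to (1.2) through all collisions. An excess of initial energy of size $o(L)$ is allowed.
2. Theorem 3.2 shows that, for arbitrary data, the only obstructions are the absence of concentration and clusters of mass exactly $8\pi$.
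3. Corollary 3.4 gives convergence uniformly on $[0,\infty)$ when the aggregates coalesce and settle at a nondegenerate minimum of $V$.

We use several known devices: symmetrization of the interaction [17], bubble analysis as in [2, 13], Nash's method [16], and a multiscale form of the logarithmic Hardy-Littlewood-Sobolev inequality [4]. The main new steps are a bound on the loss of mass that remains valid during a collision (Section 4.3) and a formula for the drag (Section 4.4).

Section 2 introduces the setting, Section 3 states the results, and Section 4 proves them.

**Notation.** We write $u(A)=\int_Au$, and $u_t$ for the density at time $t$. The Kantorovich distance between measures of mass $M$ is $\mathcal W_1$, and $\hat f(n)$, $n\in\mathbb Z^2$, are Fourier coefficients. We fix a smooth radial function $\psi$ with $1_{B(0,1)}\le\psi\le1_{B(0,2)}$. Limits are taken along sequences $\epsilon\to0$, and the index $\epsilon$ is often omitted.

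## 2 Preliminaries and well-posedness

### 2.1 Wellposedness

For fixed $\epsilon$, all derivatives of $g_\epsilon*u$ are bounded in terms of $M$. Hence smooth data with $u_0>0$ give a unique global smooth solution with $u>0$.

Let $\gamma_\epsilon$ be the kernel of $e^{\epsilon^2\Delta/2}$, and take $h_0=\gamma_\epsilon*v_0$. Then $h=\gamma_\epsilon*v$, where $\tau\partial_tv=\Delta v-\alpha v+\gamma_\epsilon*u$. Set $G_\epsilon=G*g_\epsilon$ and

$$
W=G_\epsilon*u,\quad w=v-G*\gamma_\epsilon*u,\quad \tilde w=\gamma_\epsilon*w,\quad b=\nabla(h-V),\quad j=-\nabla u+ub .
$$

Thus $h=W+\tilde w$, $(\Delta-\alpha)w=\tau\partial_tv$ and $\partial_tu=-\nabla\cdot j$. The function $w$ measures the lag of the chemical behind the cells.

With $\|w\|^2=\int(|\nabla w|^2+\alpha w^2)$, the usual free energy is

$$
E=\int u(\log u+V-h)+\tfrac12\|v\|^2=F+\tfrac12\|w\|^2,\qquad F=\int u\big(\log u+V-\tfrac12W\big).
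$$

It satisfies

$$
-\frac{dE}{dt}=D_0:=\int\frac{|j|^2}{u}+\tau\int|\partial_tv|^2 .
$$

We put $D=1+D_0$.

While the points $a_i$ are distinct, (1.2) is equivalent to

$$
\frac{\tau}{4\pi}\sum_im_i^2\big[\phi(a_i(s))-\phi(a_i(0))\big]=\int_0^s\mathcal F_\phi(a(s'))\,ds'\quad\text{for all }\phi\in C^2(\mathbb T),\tag{2.1}
$$

where

$$
\mathcal F_\phi(a)=\sum_{i<i'}m_im_{i'}\big(\nabla\phi(a_i)-\nabla\phi(a_{i'})\big)\cdot\nabla G(a_i-a_{i'})-\sum_im_i\nabla\phi(a_i)\cdot\nabla V(a_i).
$$

Note that $|\mathcal F_\phi|\le C\|\phi\|_{C^2}$.

**Proposition 2.1.** *If a maximal solution of (1.2) has a finite lifetime, then all positions converge at that time, and at least two of the limits coincide.*

At such a *collision time* we replace coinciding points by one point carrying their total mass, and restart (1.2). This associates with each finitely supported positive measure $\nu_0$ a unique continuous curve $(\nu_s)_{s\ge0}$, which we call the *sticky flow*.

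### 2.2 Assumptions

The following assumption is in force throughout. It holds for any fixed smooth data with $u_0>0$.

**Assumption 2.2.** The data $u_0^\epsilon>0$ and $v_0^\epsilon$ are smooth, $\int u_0^\epsilon=M$, and for some $C_0$,
$$|\hat v_0^\epsilon(n)|\le C_0(1+|n|^2)^{-1},\qquad E^\epsilon(0)\le C_0L.$$

For masses $m_1,\dots,m_k$ at distinct points $a_1,\dots,a_k$, define

$$
\mathcal H(a)=-L\sum_i\Gamma(m_i)-\frac1{2\pi}\sum_{i<i'}m_im_{i'}\log\frac1{|a_i-a_{i'}|}.
$$

**Definition 2.3.** A sequence of states $(u^\epsilon,v^\epsilon)$ is *aggregated* if there are masses $m_i>8\pi$ with sum $M$, convergent sequences of points $x_i^\epsilon$, radii $\rho_\epsilon=\epsilon^{1-o(1)}$ and a constant $c<1$ such that

$$
u^\epsilon(B(x_i^\epsilon,\rho_\epsilon))\to m_i,\qquad |x_i^\epsilon-x_{i'}^\epsilon|\ge\epsilon^{c}\ \ (i\ne i'),\qquad E^\epsilon\le\mathcal H(x^\epsilon)+o(L).
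$$

The limits of the points need not be distinct. Lemma 4.4(b) below gives a simpler sufficient condition:

$$
u^\epsilon\rightharpoonup\sum_im_i\delta_{x_i}\ \text{ with distinct }x_i\text{ and }m_i>8\pi,\qquad E^\epsilon\le-L\sum_i\Gamma(m_i)+o(L).
$$

An example is $u^\epsilon=\sum_im_ig_\epsilon(\cdot-x_i)$ with $w^\epsilon=0$.

## 3 Main results

### 3.1 Law of motion and coalescence

**Theorem 3.1.** *Suppose that the initial states are aggregated. Let $\nu_s$ be the sticky flow started from the weak limit of $u_0^\epsilon$. Then for every $S<\infty$,*

$$
\sup_{0\le s\le S}\mathcal W_1\big(u^\epsilon_{Ls},\nu_s\big)\longrightarrow0 .
$$

*If $s>0$ is not a collision time, then also $E^\epsilon(Ls)/L\to-\sum_x\Gamma(\nu_s(\{x\}))$.*

By even reflection, this covers the Neumann problem in a square, provided that the reflected data and potential are smooth.

The theorem also transfers to the particle system of [3]. For fixed $\epsilon$, the finite-horizon coupling proof of [3, Theorem 3.1] applies to periodic coefficients. Hence $M$ times the empirical measure converges in probability to the same limit, if the number of particles grows fast enough as $\epsilon\to0$.

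### 3.2 Arbitrary initial data

Call a time $t\ge1$ *$A$-calm* if $\int_{t-\sigma}^tD\le A\sigma$ for all $\sigma\in(0,1]$. By (4.2) and the maximal inequality, for $A\ge2$ the times $t\ge1$ that are not $A$-calm have total measure at most $CL/A$. On the slow scale this is arbitrarily small when $A$ is large.

**Theorem 3.2.** *Fix $A$, and let the times $t_\epsilon$ be $A$-calm. Along a subsequence, one of the following holds.*

*(i) The densities $u^\epsilon_{t_\epsilon}$ are bounded in $L^2(\mathbb T)$.*

*(ii) There are finitely many disjoint balls, with radii tending to zero, whose masses under $u^\epsilon_{t_\epsilon}$ tend to numbers $m_i\ge8\pi$ with $\sum_im_i=M$. If no $m_i$ equals $8\pi$, then the states at the times $t_\epsilon$ are aggregated, and $u^\epsilon_{t_\epsilon+Ls}$ converges to a sticky flow, locally uniformly in $s\ge0$.*

We do not determine which masses and positions emerge from given smooth data. Nor do we describe the motion when a cluster has mass exactly $8\pi$. That case cannot occur if $8\pi<M<16\pi$. An energy condition of the type used in [10] then gives the following.

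**Corollary 3.3.** *Let $8\pi<M<16\pi$, and let $u_0,v_0$ be independent of $\epsilon$. Suppose that $\lim E^\epsilon(0)$ is smaller than the free energy of every smooth steady state of mass $M$ of the system with $\epsilon=0$. Then, along a subsequence, $u^\epsilon_{Ls}\to M\delta_{a(s)}$ locally uniformly in $s>0$, where $\tau M\,da/ds=-4\pi\nabla V(a)$.*

### 3.3 Uniform in time convergence

**Corollary 3.4.** *In Theorem 3.1, suppose that $\nu_s$ is eventually a single point mass whose position converges to a nondegenerate local minimum of $V$. Then*

$$\sup_{t\ge0}\mathcal W_1\big(u^\epsilon_t,\nu_{t/L}\big)\longrightarrow0 .$$

## 4 Proofs

The constants $c,C>0$ are independent of $\epsilon$ and of time, and $\epsilon$ is always taken small enough.

### 4.1 The sticky flow

**Lemma 4.1.** *Let $a^\epsilon:[0,s_\epsilon]\to\mathbb T^k$ be continuous curves with distinct components, extended by constants, and let $s_\epsilon\to\bar s<\infty$. Suppose that they satisfy (2.1) on $[0,s_\epsilon]$ with a uniform error $o(1)\|\phi\|_{C^2}$. Then a subsequence converges uniformly to a continuous curve. On $[0,\bar s)$, the components of the limit are distinct and solve (1.2).*

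*Proof.* Fix $s_0$ and $\delta>0$. Take $\phi\ge0$ that vanishes at the points $a_i^\epsilon(s_0)$, equals one outside their $\delta$-neighbourhood, and has $\|\phi\|_{C^2}\le C\delta^{-2}$. By (2.1), for small $\epsilon$ no point leaves this neighbourhood while $|s-s_0|\le c\delta^2$. By continuity, each point moves by at most $2k\delta$ during that time. This gives compactness.

Suppose that two or more limit points equal $x$ at a time $s_0<\bar s$. Take $\phi$ equal to $|\cdot-x|^2$ near $x$ and zero near the other points. Since $y\cdot\nabla G(y)\to-1/2\pi$ as $y\to0$, we have $\mathcal F_\phi(a^\epsilon)\le-c$ on a short interval after $s_0$. Then $\sum m_i^2\phi(a_i)$ becomes negative, which is impossible. So the points are distinct, and we may pass to the limit in (2.1). ∎

*Proof of Proposition 2.1.* The first paragraph above gives a modulus of continuity for exact solutions, so the positions converge. If the limits were distinct, the solution could be continued. ∎

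### 4.2 Estimates at a fixed time

Near zero, $G+\frac1{2\pi}\log|x|$ is $C^1$. Hence $G_\epsilon>0$, $|\nabla G_\epsilon(x)|\le C/|x|$, and

$$
G_\epsilon(x)=\frac1{2\pi}\log\frac1{|x|+\epsilon}+O(1),\qquad \nabla G_\epsilon(x)=-\frac{x}{2\pi|x|^2}\big(1-e^{-|x|^2/4\epsilon^2}\big)+O(1).\tag{4.1}
$$

In particular $E\ge-CL$. The energy identity, Duhamel's formula and the bound $\int|j|\le\sqrt{MD_0}$ give

$$
\int_0^\infty D_0\le CL,\qquad |\hat v(n)|+|\hat w(n)|\le\frac C{1+|n|^2},\qquad \mathcal W_1(u_{t'},u_t)\le C\int_{t'}^t\sqrt{D_0}.\tag{4.2}
$$

Thus Assumption 2.2 is preserved by time shifts. Put $K=\sqrt{LD}$. Then

$$
\|w\|_{H^2}\le C\sqrt{D_0},\qquad\|\nabla\tilde w\|_\infty\le CK,\qquad\|\nabla\tilde w\|_{2p}^2\le Cp\,D^{1-1/p}\quad(p\ge2).\tag{4.3}
$$

The first bound follows from the equation for $w$, and the second from Cauchy-Schwarz in Fourier space. For the third, apply the Hausdorff-Young inequality. Use (4.2) for $|n|\le\sqrt D$, and Hölder's inequality with the $H^2$ bound for $|n|>\sqrt D$.

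We also have

$$
\nabla\cdot b=f-g_\epsilon*u,\qquad f:=\tau\partial_th+\alpha h-\Delta V,\qquad\|f\|_2\le C\sqrt D .
$$

For a Lipschitz vector field $\xi$, symmetrization gives

$$
\int j\cdot\xi=\mathcal B(\xi)+\int u\,\xi\cdot\nabla(\tilde w-V),\tag{4.4}
$$

where

$$
\mathcal B(\xi)=\int u\,\nabla\cdot\xi+\frac12\iint(\xi(y)-\xi(z))\cdot\nabla G_\epsilon(y-z)\,u(y)u(z)\,dy\,dz .
$$

By (4.3) and (4.4),

$$
|\mathcal B(\xi)|\le CK\|\xi\|_\infty.\tag{4.5}
$$

**Lemma 4.2.** *There is $\eta_*\in(0,M)$ with the following property. Let $0\le\zeta\le1$ be Lipschitz with $u(\operatorname{supp}\zeta)\le\eta_*$, and put $\zeta_*(y)=\sup_{B(y,\epsilon L)}|\nabla\zeta|$. Then*

$$
\|\zeta u\|_2^2+\int\zeta^2\frac{|\nabla u|^2}u\le C\Big(D+\int u\zeta_*^2\Big).
$$

*Moreover, $\|u\|_2^2\le C(D+\epsilon^{-2})$ at all times.*

*Proof.* Let $I=\int\zeta^2|\nabla u|^2/u$. Expanding $\int\zeta^2|j|^2/u$ and integrating by parts gives

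$$
I\le D+4\int u|\nabla\zeta|^2+2\int\zeta^2u\,\big(g_\epsilon*u+|f|\big).
$$

Since $g_\epsilon\le1$ outside $B(0,\epsilon L)$,

$$\zeta\,(g_\epsilon*u)\le g_\epsilon*(\zeta u)+(|\cdot|g_\epsilon)*(\zeta_*u)+M.$$

The function $|\cdot|g_\epsilon$ is bounded in $L^2$. Hence $I\le C(D+\int u\zeta_*^2+\|\zeta u\|_2^2)$. The embedding $W^{1,1}\subset L^2$ gives

$$\|\zeta u\|_2^2\le C\,u(\operatorname{supp}\zeta)\Big(I+\int u|\nabla\zeta|^2+1\Big).$$

The first claim follows by absorption. For the second, take $\zeta=1$ and use $g_\epsilon*u\le C\epsilon^{-2}$. ∎

Fix a point $x$, and for $\ell\le1/4$ put $\xi_\ell(y)=(y-x)\psi((y-x)/\ell)$. Define

$$
N_\ell=N_\ell(x)=u(B(x,\ell)),\qquad \beta_\ell=\int_{|y-x|\ge\ell}\frac{\ell\,u(y)}{|y-x|}\,dy,\qquad R_\ell=\iint_{B(x,\ell)^2}e^{-|y-z|^2/4\epsilon^2}u(y)u(z).
$$

In $\mathcal B(\xi_\ell)$, the terms involving a point outside $B(x,\ell)$ are $O(\beta_\ell)$. So (4.1) gives the local virial identity

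$$
N_\ell(N_\ell-8\pi)-R_\ell=-4\pi\mathcal B(\xi_\ell)+O(\beta_\ell+\ell).\tag{4.6}
$$

For $\epsilon\le\ell_1\le\ell_2$ we have $R_{\ell_2}-R_{\ell_1}\le(N_{\ell_2}-N_{\ell_1})^2+C\beta_{\ell_1}$. Subtracting (4.6) at the two radii yields

$$
(N_{\ell_2}-N_{\ell_1})(2N_{\ell_1}-8\pi)\le C\big(\beta_{\ell_1}+\beta_{\ell_2}+\ell_2+|\mathcal B(\xi_{\ell_2}-\xi_{\ell_1})|\big).\tag{4.7}
$$

**Lemma 4.3.** *Let $\delta>0$, $\lambda\ge\epsilon$ and $N_\lambda(x)\ge\delta$. The following hold for all $\Lambda\ge1$, with constants depending on $\delta$.*

*(a) $u(\{\Lambda\lambda\le|\cdot-x|\le1/(\Lambda K)\})\le C\Lambda^{-c}$.*

*(b) If $\Lambda^3\lambda K\le1$, then $|N_{\Lambda\lambda}(N_{\Lambda\lambda}-8\pi)-R_{\Lambda\lambda}|\le C\Lambda^{-c}$.*

*(c) If $N_\lambda(x)\ge8\pi+\delta$ and $\lambda K\le c$, then there is $y\in B(x,C\lambda)$, independent of $\Lambda$, with*
$$u(\{\Lambda\epsilon\le|\cdot-y|\le1/(\Lambda K)\})\le C\Lambda^{-c}.$$

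*Proof.* We may assume $\lambda K\le1$. Put $\vartheta_\ell=\beta_\ell+K\ell$, and let $\lambda\le\ell_1\le\ell_2\le1/K$. By (4.5) and (4.6), $N_{\ell_1}\ge8\pi-C\vartheta_{\ell_1}$. Therefore

$$N_{\ell_2}-N_{\ell_1}\le C(\vartheta_{\ell_1}+\vartheta_{\ell_2}).$$

This follows from (4.7) if $\vartheta_{\ell_1}$ is small, and is trivial otherwise.

Let $H(\sigma)=N_{e^{-\sigma}/K}-N_{\lambda e^\sigma}$ for $0\le\sigma\le\sigma_0=\frac12\log\frac1{\lambda K}$. By Fubini's theorem, $\int_{\ell_1}^{\ell_2}\beta_\ell\,d\ell/\ell\le N_{\ell_2}-N_{\ell_1}+\beta_{\ell_2}$. Also

$$\beta_{e^{-\sigma}/K}\le\int_0^\sigma e^{\sigma'-\sigma}H(\sigma')\,d\sigma'+Me^{-\sigma}.$$

Together these give

$$
\int_\sigma^{\sigma_0}H\le C\Big(H(\sigma)+\int_0^\sigma e^{\sigma'-\sigma}H(\sigma')\,d\sigma'+e^{-\sigma}\Big).
$$

Taking $\sigma=0$ shows that $\int H\le C$. Multiplying by $ce^{c\sigma}$, with $c\le1/2$, and integrating gives

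$$\int(e^{c\sigma}-1)H\le Cc\Big(1+\int e^{c\sigma}H\Big).$$

For small $c$ we obtain $\int e^{c\sigma}H\le C$. Since $H$ is nonincreasing, (a) follows.

By (a), $\beta_{\Lambda\lambda}\le C\Lambda^{-c}+M\Lambda^2\lambda K$. So (b) follows from (4.5) and (4.6).

For (c), use (b) with a large fixed $\Lambda$ to get $R_{\Lambda\lambda}\ge\delta$. Then some $y\in B(x,\Lambda\lambda)$ has $N_{C\epsilon}(y)\ge\delta/2M$. Apply (a) at $y$. ∎

**Lemma 4.4.** *Fix $m_i>8\pi$ with sum $M$. Let $\epsilon\le r\le1/10$, and let the points $a_i$ be at mutual distance at least $10r$. Suppose that $u(B(a_i,r))\ge m_i-\eta$ for all $i$, where $0\le\eta\le1$.*

*(a) If $D\le\epsilon^{-2}$, then $F\le\mathcal H(a)+C\big(\eta L+\log(r/\epsilon)+1\big)$.*

*(b) For each $i$ and $\ell\in[\epsilon,r]$ there is $y\in\bar B(a_i,r)$ with*

$$
F\ge\mathcal H(a)+\log(\ell/\epsilon)\min\big\{(m_i-N_\ell(y))_+,\ m_i-8\pi\big\}-C(\eta L+\log L).
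$$

*Proof.* For (a), Jensen's inequality and Lemma 4.2 give $\int u\log u\le2ML+C$. Bound $\int uW$ from below by (4.1), keeping only the mass in the balls.

For (b), put $P(x)=\frac1{4\pi}\int_\epsilon^1\min(N_\sigma(x),8\pi)\,d\sigma/\sigma$. Apply Jensen's inequality to the measure $d\min(N_\sigma,8\pi)/8\pi$, whose mass is at most one. This gives

$$e^{P(x)}\le1+\int\max(|x-y|,\epsilon)^{-2}u(y)\,dy .$$

Hence $\int e^P\le CL$, and so $\int u(\log u-P)\ge-C\log L$. Since $W=\frac1{2\pi}\int_\epsilon^1N_\sigma\,d\sigma/\sigma+O(1)$, we obtain

$$
F\ge-\int_\epsilon^1\int u(x)\Big(\frac{N_\sigma(x)}{4\pi}-2\Big)_+dx\,\frac{d\sigma}\sigma-C\log L .\tag{4.8}
$$

This inequality holds for every density of mass $M$.

The mass outside the balls is at most $C\eta$. For $x\in B(a_i,r)$,

$$N_\sigma(x)\le\sum_{i':\,|a_i-a_{i'}|\le2\sigma}m_{i'}+C\eta .$$

Inserting these bounds in (4.8) gives $F\ge\mathcal H(a)-C(\eta L+\log L)$. To gain the additional term, let $y$ maximize $N_\ell$ over $\bar B(a_i,r)$, and use $N_\sigma\le N_\ell(y)$ on that ball for $\sigma\le\ell$. ∎

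### 4.3 Persistence of the aggregates

The next proposition follows the aggregates until two of them almost touch.

**Proposition 4.5.** *Let the data be aggregated, and let $S>0$. There are times $T\le LS$, radii $\rho=\epsilon^{1-o(1)}$ and continuous curves $a_i$ with $|a_i(0)-x_i^\epsilon|\to0$, such that the following hold uniformly on $[0,T]$.*

*(a) The balls $B(a_i(t),\rho)$ are disjoint and have masses $m_i+o(1)$. Moreover, $E(t)=\mathcal H(a(t))+o(L)$.*

*(b) The curve $s\mapsto a(Ls)$ satisfies (2.1) with error $o(1)\|\phi\|_{C^2}$.*

*(c) Either $T=LS$, or $\min_{i\ne i'}|a_i(T)-a_{i'}(T)|=\epsilon^{1-o(1)}$.*

It suffices to prove this for each fixed small $\kappa>0$, with $\rho=\epsilon^{1-\kappa}$ and with $\epsilon^{1-12\kappa}$ in (c). One then lets $\kappa\to0$ slowly. In Sections 4.3 and 4.4, constants may depend on $\kappa$, $S$ and the masses. Note that $\int_0^{LS}D\le CL$.

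Define the centres by

$$
\int(x-a_i)\,\psi\Big(\frac{x-a_i}{2\rho}\Big)u_t(x)\,dx=0 .\tag{4.9}
$$

At time zero, the left side equals $m_i(x_i^\epsilon-a_i)+o(\rho)$ uniformly for $a_i\in B(x_i^\epsilon,\rho/2)$. So it has a zero within $o(\rho)$ of $x_i^\epsilon$. We call $B(a_i,\rho)$ the $i$-th *core*, and put

$$
d=\min\Big(1,\min_{i\ne i'}|a_i-a_{i'}|\Big),\qquad r=\epsilon^\kappa d,\qquad \eta=\frac1L+\sum_i\big(m_i-u(B(a_i,\rho))\big)_+ .
$$

Then $\eta(0)=o(1)$, and the mass outside the cores is at most $\eta$. Let $\eta'\le\eta$ be the total mass of the annuli $B(a_i,2r)\setminus B(a_i,2\rho)$.

Let $T$ be the first time at which $t=LS$, or $d=\epsilon^{1-12\kappa}$, or $\eta=\eta_1$. Here $\eta_1$ is a small constant, on which the constants $C$ below do not depend.

The derivative of (4.9) with respect to $a_i$ is $-m_i\,\mathrm{Id}+O(\eta)$. The implicit function theorem therefore continues the centres up to time $T$, with

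$$|\dot a_i|+|\dot d|\le C\sqrt D .$$

By Lemma 4.3(a), two cores cannot be closer than $c/K$. Hence

$$
d^{-2}\le CLD.\tag{4.10}
$$

To measure the mass of an aggregate we average over many scales. Put

$$
\omega(\sigma)=\min\Big\{\Big(\frac\sigma{\epsilon^{3\kappa}}\Big)^3,\ 1,\ \Big(\frac{\epsilon^{2\kappa}}\sigma\Big)^4\Big\}\,\psi\Big(\frac{2\sigma}{\epsilon^\kappa}\Big)\Big(1-\psi\Big(\frac\sigma{\epsilon^{10\kappa}}\Big)\Big),\qquad\Psi(\sigma)=\int_\sigma^\infty\omega(\sigma')\frac{d\sigma'}{\sigma'} .
$$

Then $\Psi(0)=\kappa L+O(1)$. Near both ends of the support of $\omega$, the minimum is $O(\epsilon^\kappa\sigma^2)$. Hence, whenever $\sigma'/\sigma\in[1/4,4]$,

$$
\sigma\omega'(\sigma)\le3\omega(\sigma)+C\epsilon^\kappa\sigma^2,\qquad\omega(\sigma')+\sigma'|\omega'(\sigma')|\le C\big(\omega(\sigma)+\epsilon^\kappa\sigma^2\big).\tag{4.11}
$$

Define

$$\mathfrak m_i(t)=\frac1{\Psi(0)}\int\Psi\Big(\frac{|x-a_i|}d\Big)u_t(x)\,dx .$$

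This lies between $u(B(a_i,2\rho))$ and $u(B(a_i,r))$. Differentiating (4.9) gives

$$
\mathfrak m_i\dot a_i=\int_{B(a_i,r)}j+O\big(\sqrt{\eta'D}\big).\tag{4.12}
$$

**Lemma 4.6.** *Let $\Omega=\mathbb T\setminus\bigcup_iB(a_i,r)$. Almost everywhere on $[0,T]$,*

$$
-C\eta\log(1/\eta)\,\frac DL\le\dot{\mathfrak m}_i\le C\,\frac DL,\qquad\|u\|_{L^2(\Omega)}^2\le CD .
$$

*Proof.* Use coordinates centred at $a_i$. Write $\omega=\omega(|x|/d)$, $\xi=-\omega x/|x|^2$ and $Q=\int u\omega/|x|^2$. By (4.4),

$$
\Psi(0)\dot{\mathfrak m}_i=\mathcal B(\xi)+\int u\,\xi\cdot\big(\nabla\tilde w-\nabla V-\dot a_i-x\dot d/d\big).
$$

By (4.10), $\epsilon^\kappa d^{-2}\le\eta D$. The field $\xi$ vanishes on all the cores. We estimate the parts of $\mathcal B(\xi)$ as follows.

- By (4.11), $\int u\nabla\cdot\xi\ge-3Q-C\eta D$.
- On $\operatorname{supp}\xi$ we have $\epsilon^{-\kappa}\rho\le|x|\le\epsilon^\kappa d$. By (4.1), pairs with one point in the $i$-th core contribute at least $(\frac{m_i-\eta}{2\pi}-o(1))Q\ge4Q$. Pairs with one point in another core contribute $o(Q)$.
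- By (4.11), $|\xi(y)-\xi(z)|/|y-z|$ is at most a constant times $\epsilon^\kappa d^{-2}$ plus the values of $\omega/|x|^2$ at $y$ and $z$. So pairs outside the cores contribute $O(\eta(Q+D))$.

Thus $\mathcal B(\xi)\ge\frac34Q-C\eta D$.

The remaining integral is bounded in absolute value by

$$C\sqrt Q\,\Big(\eta D+\int u\omega|\nabla\tilde w|^2\Big)^{1/2}.$$

Lemma 4.2 with $\zeta=\omega$ gives $\|\omega u\|_2^2\le C(D+Q)$, and $\|\omega u\|_1\le\eta$. Use Hölder's inequality and (4.3) with $p=\log(1/\eta)$:

$$
\int u\omega|\nabla\tilde w|^2\le Cp\,\eta^{1-2/p}(D+Q)^{1/p}D^{1-1/p}\le C\eta\log(1/\eta)(D+Q).
$$

For small $\eta_1$ it follows that

$$\Psi(0)\dot{\mathfrak m}_i\ge\tfrac12Q-C\eta\log(1/\eta)D .$$

On the other hand, $|\int j\cdot\xi|\le\sqrt{DQ}$, so $|\Psi(0)\dot{\mathfrak m}_i|\le C\sqrt{DQ}$. Hence $Q\le CD$, and both bounds on $\dot{\mathfrak m}_i$ follow.

Finally, apply Lemma 4.2 with a cutoff that vanishes on the balls $B(a_i,\epsilon^{5\kappa/2}d)$ and equals one outside their doubles. The bounds on $Q$ give $\int u\zeta_*^2\le CD$. ∎

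**Lemma 4.7.** *There are absolutely continuous vectors $P_i$ on $[0,T]$ with $|P_i|\le Cr$ and*

$$
|\mathfrak m_i\dot a_i-\dot P_i|\le C\big(L^{-1/2}+\eta'\big)\sqrt D+CrD .
$$

*Proof.* Let $Z(x)=x\,\chi(L^{-1}\log|x|)$, where $\chi$ is smooth, equals one on $(-\infty,-2\kappa]$ and vanishes on $[-\kappa,\infty)$. Put $\zeta=d\,Z((x-a_i)/d)$. This field is supported in $\bar B(a_i,r)$ and satisfies

$$|\nabla\zeta|\le C,\qquad\|\zeta\|_2\le Cr^2,\qquad\|\zeta\|_{H^2}\le CL^{-1/2}.$$

Let $P_i=\int v\,(\Delta-\alpha)\zeta$. By (4.2),

$$|P_i|\le C\sum_n|\hat\zeta(n)|\le C\|\zeta\|_2^{1/2}\|\zeta\|_{H^2}^{1/2}\le Cr.$$

The equation for $v$ gives

$$
\dot P_i=\int\partial_tv\,(\Delta-\alpha)\zeta+\tau\int\partial_tv\,\partial_t\zeta-\int(\gamma_\epsilon*u)\,\partial_t\zeta .
$$

Here $\partial_t\zeta=-(\nabla\zeta)\dot a_i+O(\epsilon^\kappa\sqrt D)$. The first term is $O(\sqrt{D/L})$ and the second is $O(rD)$. For the third, note that $\int(\gamma_\epsilon*u)\nabla\zeta=\mathfrak m_i\,\mathrm{Id}+O(\eta'+\epsilon)$. ∎

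The next lemma shows that the chemical keeps up with the aggregates, even during a collision.

**Lemma 4.8.** *If $t\le T$ and $r(t)^2D(t)\le1$, then $\|w_t\|^2\le o(L)+C\int_0^t\eta D$.*

*Proof.* By Lemma 4.4(b), $\|w_0\|^2=2(E(0)-F(0))=o(L)$.

Let $t'\le t$. On $[t',t]$ we have $r\le r(t)+C\epsilon^\kappa\int_{t'}^t\sqrt D$. Since $\eta\ge1/L$ and $\mathfrak m_i=m_i+O(\eta)$, Lemma 4.7 gives

$$|a_i(t)-a_i(t')|\le C\int_{t'}^t\sqrt{\eta D}+CLr(t).$$

Let $|n|\le1/r(t)$, so that $|n|\rho\le\epsilon^\kappa$. By (4.12), on $[0,t]$ the time derivative of $\int e^{-\mathrm in\cdot x}u-\sum_im_ie^{-\mathrm in\cdot a_i}$ is $O(|n|\sqrt{\eta D})$. Hence

$$
|\hat u_t(n)-\hat u_{t'}(n)|\le C|n|\Big(\int_{t'}^t\sqrt{\eta D}+Lr(t)\Big).
$$

Put $\mu_n=(|n|^2+\alpha)/\tau$. Duhamel's formula for $w$, followed by an integration by parts in time, gives

$$
\hat w_t(n)=e^{-\mu_nt}\hat w_0(n)-\frac{e^{-\epsilon^2|n|^2/2}}{\tau}\int_0^\infty e^{-\mu_n\sigma}\big[\hat u_t(n)-\hat u_{(t-\sigma)_+}(n)\big]\,d\sigma .
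$$

The last term, multiplied by $1+|n|$, is therefore at most

$$C\int_0^te^{-\mu_n\sigma}\sqrt{\eta D}(t-\sigma)\,d\sigma+CLr(t).$$

Square this and sum over $|n|\le1/(Lr(t))$. Since $\sum_ne^{-\mu_n(\sigma+\sigma')}\le C/(\sigma+\sigma')$, Hilbert's inequality bounds the sum by $C\int_0^t\eta D+C$.

The frequencies $1/(Lr(t))<|n|\le1/r(t)$ contribute at most $C\log L$ to $\|w_t\|^2$, by (4.2). The higher frequencies contribute at most $Cr^2D$, by (4.3). ∎

*Proof of Proposition 4.5(a) and (c).* Put

$$J(t)=J_0+\frac1L\int_0^t\eta\log(1/\eta)\,D,$$

where $J_0\to0$ slowly enough to dominate the $o(1)$ terms below. If $\eta_1$ is small, then $J$ is small on $[0,T]$. By Lemma 4.6, $\mathfrak m_i\ge m_i-CJ$. We claim that

$$
E(t)\le\mathcal H(a(t))+CLJ(t).\tag{4.13}
$$

Let $\theta=r(t)^2L^4$. During a time interval of length $\theta$, the centres move by at most $C\sqrt{\theta L}=o(d(t))$. So $\mathcal H$ changes by $O(1)$ on $[(t-\theta)_+,t]$. If $t\le\theta$, then (4.13) follows from $E(t)\le E(0)$.

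Otherwise choose $t'\in[t-\theta,t]$ with $D(t')\le CL/\theta$. At that time $rK\le C/L$. Lemma 4.3(c), with $\lambda=\rho$ and $\Lambda=\sqrt L$, gives points $y_i\in B(a_i(t'),C\rho)$ with

$$u_{t'}\big(B(y_i,\epsilon\sqrt L)\big)\ge\mathfrak m_i(t')-o(1)\ge m_i-CJ(t).$$

Lemmas 4.4(a) and 4.8 now bound $E(t')$ by the right side of (4.13). The claim follows because $E(t)\le E(t')$.

Next apply Lemma 4.4(b) at time $t$, with radius $r(t)$, mass defect $CJ(t)$ and $\ell=\epsilon^{1-\kappa/2}$. Comparison with (4.13) gives $y\in\bar B(a_i,r)$ with $N_\ell(y)\ge m_i-CJ$. The ball $B(y,\ell)$ must meet the $i$-th core, so it lies in $B(a_i,2\rho)$. The rest of $B(a_i,4\rho)$ has mass at most $\eta+CJ$. So (4.9) forces $|y-a_i|\le\rho/2$, and $B(y,\ell)$ lies inside the core.

Hence $\eta\le CJ$, and therefore

$$\dot J\le CJ\log(1/J)\,\frac DL .$$

Since $\int_0^TD/L\le C$, this gives $\log(1/J(T))\ge c\log(1/J_0)\to\infty$. Thus $\eta=o(1)$ on $[0,T]$, and $\eta$ never reaches $\eta_1$. This proves (c). Part (a) follows from (4.13) and Lemma 4.4(b). ∎

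The negative variation of $\mathfrak m_i$ is at most $CJ(T)$, and $\mathfrak m_i=m_i+o(1)$. Consequently

$$
\int_0^T|\dot{\mathfrak m}_i|\,dt=o(1).\tag{4.14}
$$

### 4.4 The law of motion

Let $D^*(t)=\sup_{0<\sigma\le LS-t}\sigma^{-1}\int_t^{t+\sigma}D$. The weak maximal inequality gives

$$
\int_I\sqrt{D^*}\le C\sqrt{L|I|}\qquad\text{for measurable }I\subset[0,LS].\tag{4.15}
$$

The following lemma identifies the force exerted by the lag $w$ as a friction with coefficient $\tau W/2$. It does not require any concentration.

**Lemma 4.9.** *For $\|\xi\|_{C^1}\le C$ and $t\le LS$,*

$$
\int_0^t\!\!\int u\,\xi\cdot\nabla\tilde w=-\frac\tau2\int_0^t\!\!\int W\,j\cdot\xi+O\Big(\sqrt L+\int_0^t\sqrt{D_0}\,\log(2D^*)\Big).
$$

*Proof.* Put $\mathcal K_\sigma=-e^{\sigma(\Delta-\alpha)/\tau}\nabla^2G_\epsilon$. Duhamel's formula reads

$$
\nabla\tilde w_t=e^{t(\Delta-\alpha)/\tau}\nabla\tilde w_0-\int_0^t\mathcal K_{t-t'}*j_{t'}\,dt' .
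$$

By (4.2), the first term is $O(t^{-1/2}e^{-ct})$, so it contributes $O(1)$. The second contributes $-\int_0^t\int j_{t'}\cdot\Xi_{t'}$, where

$$
\Xi_{t'}(y)=\int_0^{t-t'}\!\!\int\mathcal K_\sigma(x-y)\,\xi(x)\,u_{t'+\sigma}(x)\,dx\,d\sigma .
$$

The Fourier series shows that $|\mathcal K_\sigma|\le Ce^{-c\sigma}\sigma^{-1}$ and $|\nabla\mathcal K_\sigma|\le Ce^{-c\sigma}\sigma^{-3/2}$. Also $\mathcal W_1(u_{t'+\sigma},u_{t'})\le C\sigma\sqrt{D^*(t')}$. Replacing $u_{t'+\sigma}$ by $u_{t'}$ therefore changes $\Xi_{t'}$ by at most

$$C\int_0^\infty e^{-c\sigma}\min\Big(\frac1\sigma,\sqrt{\frac{D^*(t')}\sigma}\Big)d\sigma\le C\log(2D^*(t')).$$

Extending the $\sigma$-integral to infinity changes it by at most $C\int_{t-t'}^\infty e^{-c\sigma}d\sigma/\sigma$. This is bounded in $L^2(dt')$, so it contributes $O(\sqrt L)$.

Finally, $G*G-\frac1{8\pi}|x|^2\log|x|$ is $C^2$ near zero. Hence

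$$\int_0^\infty\mathcal K_\sigma\,d\sigma=-\tau\,\nabla^2(G*G)*g_\epsilon=\frac\tau2\,G_\epsilon\,\mathrm{Id}+O(1).$$

Since $G_\epsilon*(\xi u)=W\xi+O(1)$, the lemma follows. ∎

*Proof of Proposition 4.5(b).* Let $\|\phi\|_{C^2}\le1$ and $\xi=\nabla\phi$.

**Step 1: good times.** Call $t\le T$ *good* if $D(t)\le L^{10}$. The other times have measure $O(L^{-9})$, and the integral of $\sqrt D$ over them is $O(L^{-4})$.

At good times $d\ge L^{-6}$ by (4.10), so $E=-L\sum\Gamma(m_i)+o(L)$ by part (a). Thus $\int D_0=o(L)$ between the first and the last good time. Apply Cauchy-Schwarz and (4.15) on that interval and on its complement. This gives

$$
\int_0^T\sqrt{D_0}\,(D^*)^{1/4}\,dt=o(L).\tag{4.16}
$$

At good times, Lemma 4.3(c) with $\Lambda\le\epsilon^{-\kappa/2}$ gives points $y_i$ such that

$$
\eta'\le\epsilon^c,\qquad\int_{B(a_i,r)}u(x)\log^2\Big(2+\frac{|x-y_i|}\epsilon\Big)dx\le C .\tag{4.17}
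$$

For the first bound, note that $B(y_i,\epsilon^{1-\kappa/2})$ meets the core, and so lies in $B(a_i,2\rho)$.

**Step 2: the force.** The integrands in $\mathcal B(\xi)$ are bounded, so the mass outside the cores contributes $o(1)$. Pairs of distinct cores give the first sum in $\mathcal F_\phi(a)$ up to $o(1)$, because $\rho=o(d)$.

The terms involving only the $i$-th core equal $\mathcal B(\xi')+o(1)$, where

$$\xi'=(\xi-\xi(a_i))\,\psi((\cdot-a_i)/r).$$

At good times $|\mathcal B(\xi')|\le CKr=o(1)$ by (4.5). Therefore

$$\mathcal B(\xi)-\int u\,\xi\cdot\nabla V=\mathcal F_\phi(a)+o(1)$$

at good times. Both sides are bounded at all times.

Integrate (4.4) in time. Its left side is $\frac d{dt}\int u\phi$, whose integral is bounded. By Lemma 4.9 and (4.16),

$$
\frac\tau2\int_0^t\!\!\int W\,j\cdot\xi=\int_0^t\mathcal F_\phi(a)+o(L).\tag{4.18}
$$

**Step 3: the drag.** By Lemma 4.6 and interpolation,

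$$\int_\Omega uW^2\le\|u\|_{L^2(\Omega)}\|W\|_4^2\le C\sqrt D,\qquad\|G_\epsilon*(u1_\Omega)\|_\infty\le C\|u\|_{L^{4/3}(\Omega)}\le CD^{1/4}.$$

Put $U_i=\sum_{i'\ne i}\mathfrak m_{i'}G(a_i-a_{i'})$. At good times, (4.1) and (4.17) then give

$$\int_{B(a_i,r)}u\,\Big|W-\frac{L\mathfrak m_i}{2\pi}-U_i\Big|^2\le C\sqrt D .$$

Combine these bounds with (4.12) and (4.16). At the remaining times all terms are $O(L\sqrt D)$, which is negligible by Step 1. We obtain

$$
\int_0^t\!\!\int W\,j\cdot\xi=\sum_i\int_0^t\Big(\frac{L\mathfrak m_i}{2\pi}+U_i\Big)\,\xi(a_i)\cdot\mathfrak m_i\dot a_i+o(L).\tag{4.19}
$$

The terms containing $U_i$ are $o(L)$. Indeed, $c_i=U_i\,\xi(a_i)$ is $O(L)$ at all times and $O(\log L)$ at good times. Also $r|\dot c_i|\le C\epsilon^\kappa LD$. Use Lemma 4.7 for $\mathfrak m_i\dot a_i$. Integration by parts gives $\int c_i\cdot\dot P_i=o(1)$, and the remainder contributes $O(\sqrt L\log L)$.

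For the main terms, integration by parts and (4.14) give

$$\int_0^t\mathfrak m_i^2\,\frac d{dt}\phi(a_i)=m_i^2\big[\phi(a_i(t))-\phi(a_i(0))\big]+o(1).$$

Insert (4.19) in (4.18) and divide by $L$. This is (2.1) with error $o(1)$. ∎

### 4.5 Proofs of Theorem 3.1 and Corollary 3.4

*Proof of Theorem 3.1.* We use induction on the number $k$ of masses in Definition 2.3. Since the limit is unique, we may pass to subsequences.

Apply Proposition 4.5 with horizon $S+1$, and let $T/L\to\bar s$. By Lemma 4.1, the curves $a(L\,\cdot)$ converge uniformly. The limit has distinct components and solves (1.2) on $[0,\bar s)$. In particular $\bar s=0$ if two initial points have the same limit. Together with Proposition 4.5(a), this proves the theorem up to time $T$. If $\bar s>S$ we are done, and this is always the case when $k=1$.

Otherwise the second alternative of Proposition 4.5(c) holds. Along a subsequence, the limits

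$$\sigma_{ii'}=\lim L^{-1}\log\frac1{|a_i(T)-a_{i'}(T)|}\in[0,1]$$

exist. Declare distinct $i,i'$ equivalent if $\sigma_{ii'}=1$. By the triangle inequality this defines an equivalence relation, and it has fewer than $k$ classes. The cores of each class lie in a ball of radius $\epsilon^{1-o(1)}$. For each class,

$$\Gamma\Big(\sum_im_i\Big)=\sum_i\Gamma(m_i)+\frac1{2\pi}\sum_{i<i'}m_im_{i'} .$$

So replacing each class by one point with its total mass changes $\mathcal H$ by $o(L)$. The states at time $T$ are therefore aggregated with fewer masses, and their weak limit is $\nu_{\bar s}$.

The induction hypothesis, applied from time $T$, completes the proof. For the energy statement, the time shift $T-L\bar s=o(L)$ is harmless because $E$ is monotone. ∎

*Proof of Corollary 3.4.* Choose $s_1>0$ after the last collision. By Theorem 3.1 and monotonicity,

$$E(t)\le-L\Gamma(M)+o(L)\qquad\text{for all }t\ge Ls_1.$$

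By (4.8), at each such time some ball of radius $\epsilon^{1-o(1)}$ has mass $M-o(1)$. So along a subsequence, the states at any times $t_\epsilon\ge Ls_1$ are aggregated with $k=1$.

Let $x_*$ be the minimum, and let $\delta$ be small. The one-point flow preserves $\bar B(x_*,\delta)$, and maps it into $B(x_*,\delta/2)$ in some time $S$. Put $e(t)=\mathcal W_1(u_t,M\delta_{x_*})/M$. Theorem 3.1 and an argument by contradiction give the following for small $\epsilon$. If $t\ge Ls_1$ and $e(t)\le\delta$, then $e\le2\delta$ on $[t,t+LS]$ and $e(t+LS)\le\delta$.

Use Theorem 3.1 up to a fixed slow time after $s_1$ at which the limit point lies in $B(x_*,\delta/2)$. Then iterate the preceding statement, and let $\delta\to0$. ∎

### 4.6 Arbitrary initial data

We use the theorem of Chen and Li [5]: if $-\Delta\Phi=e^\Phi$ on $\mathbb R^2$ and $\int e^\Phi<\infty$, then $\int e^\Phi=8\pi$.

*Proof of Theorem 3.2.* We pass to subsequences freely. In Steps 1 to 3 the time is $t_\epsilon$, so $D\le A$.

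**Step 1: rescaled limits.** Let $\epsilon\ll\ell\ll1$, and suppose that $\ell^2u(y_\epsilon+\ell\,\cdot)$ converges vaguely to a measure $\nu$ on $\mathbb R^2$. Suppose also that, outside a finite set, every point has a neighbourhood of rescaled mass at most $\eta_*$.

By Lemma 4.2, the square roots of the rescaled densities are bounded in $H^1_{\rm loc}$ off that set. After rescaling, $j\to0$ in $L^1_{\rm loc}$ and $\nabla(\tilde w-V)\to0$ in $L^4_{\rm loc}$. Moreover,

$$\nabla W\to\nabla\Phi:=-\frac1{2\pi}\frac x{|x|^2}*\nu\qquad\text{in }L^{3/2}_{\rm loc}.$$

So off the finite set, $\nu$ has a density $\bar u$ with $\nabla\bar u=\bar u\nabla\Phi$. Thus $\bar u$ is a constant multiple of $e^\Phi$. There are two consequences.

- If $\nu$ has an atom of mass at least $4\pi$, then $e^\Phi$ is not integrable near it, so $\bar u=0$.
- If the finite set is empty and $\nu\ne0$, then $\nu$ has mass $8\pi$ by [5].

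**Step 2: selection of the clusters.** First select successively points $y_i$ with $\liminf N_\epsilon(y_i)>0$ and $|y_i-y_{i'}|\gg\epsilon$. Put $\lambda_i=\epsilon$. By Lemma 4.3(b), the mass

$$m_i=\lim_{\Lambda\to\infty}\lim_{\epsilon\to0}N_{\Lambda\lambda_i}(y_i)$$

satisfies $m_i(m_i-8\pi)\ge\liminf R_\epsilon>0$. So $m_i>8\pi$, and this selection terminates.

Let $q(x)$ be the minimum of $1$ and the distance from $x$ to the points selected so far. Let $\lambda(x)$ be the smallest $\ell\ge\epsilon$ with $N_\ell(x)\ge\eta_*$. If $\max q/\lambda\to\infty$, add a maximizer as a new point $y_i$, and put $\lambda_i=\lambda(y_i)$.

Then $\lambda_i\gg\epsilon$, since the first selection has terminated. Also $\lambda\ge\lambda_i/2$ on $B(y_i,q(y_i)/2)$, with $q$ computed before the addition. By Step 1, the limit at scale $\lambda_i$ has no atoms and has mass $m_i=8\pi$. Because these limits have no atoms, $|y_i-y_{i'}|\gg\lambda_i+\lambda_{i'}$ for all $i\ne i'$.

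The procedure therefore stops with $k\le M/8\pi$ points, and then $\lambda\ge cq$. If $k=0$, Lemma 4.2 gives (i). We assume from now on that $k\ge1$.

**Step 3: no mass at intermediate scales.** Fix $i$, and let $\lambda_i\ll\ell'\le\ell''\ll1$. We show that the set

$$\{x:\ \ell'\le|x-y_i|=q(x)\le\ell''\}$$

has mass $o(1)$. By Step 1, if $\lambda_i\ll\ell\ll1$, then the shell $\{\ell\le|x-y_i|\le2\ell,\ q(x)\ge\ell/2\}$ has mass $o(1)$.

Fix a large $\Lambda$. Our set is covered by boundedly many such shells and at most $k$ annuli $\{\ell_1\le|x-y_i|\le\ell_2\}$ for which no $|y_i-y_{i'}|$ lies in $(\ell_1/\Lambda,\Lambda\ell_2)$. For such an annulus, the shell estimate gives $\beta_{\ell_1}+\beta_{\ell_2}\le C/\Lambda+o(1)$.

On a dyadic shell of radius $\ell\in[\ell_1,2\ell_2]$, Lemma 4.2 gives $\|u\|_{4/3}\le C\ell^{-1/2}$. Since $\|\nabla\tilde w\|_4\le C$, (4.4) yields $|\mathcal B(\xi_{\ell_2}-\xi_{\ell_1})|\le C\sqrt{\ell_2}$. Also $N_{\ell_1}\ge8\pi-o(1)$. By (4.7), the annulus has mass at most $C/\Lambda+o(1)$. Letting $\Lambda\to\infty$ proves the claim.

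Hence the weak limit of $u_{t_\epsilon}$ is $\sum_im_i\delta_{\lim y_i}+\bar u\,dx$ for some density $\bar u$.

**Step 4: no diffuse mass.** Suppose that $\bar u\ne0$. We first show that $u_{t_\epsilon}\ge c$ everywhere.

By (4.2) and calmness, there are a ball $B$ and a fixed $\sigma\in(0,1]$ such that $u_t(B)\ge c$ and $u_t(2B)\le\eta_*$ on $[t_\epsilon-\sigma,t_\epsilon]$. By Lemma 4.2, the set $\{u_t\ge c\}$ then has area at least $c/D(t)$, after decreasing $c$.

Let $z=\log(e+1/u)$. Since $e^{-z}$ is a concave function of $u$,

$$
\partial_tz-\Delta z+b\cdot\nabla z+|\nabla z|^2\le\frac{\nabla\cdot b}{1+eu}\le|f| .\tag{4.20}
$$

Put $\bar z=\int z$. Integrate (4.20), using $\nabla\cdot b\le|f|$ and the Poincaré inequality. This gives

$$
\frac{d\bar z}{dt}+\frac12\|\nabla z\|_2^2\le CD+C\sqrt D\,\bar z,\qquad\|\nabla z\|_2^2\ge\frac{c\,(\bar z-C)_+^2}{D}.
$$

The integral of $D$ over the time interval is bounded. By Cauchy-Schwarz, the integral of $1/D$ over its first half is bounded below. This Riccati inequality therefore gives $\bar z\le C$ on the second half, whatever the initial value. Integrating once more, we find a time $t_1\in[t_\epsilon-\sigma/2,t_\epsilon-\sigma/4]$ with $\|z_{t_1}\|_2\le C$.

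Fix $x$, and let $p_\theta$ solve $\partial_\theta p=\Delta p+\nabla\cdot(b_{t_\epsilon-\theta}\,p)$ with $p_0=\delta_x$. Each $p_\theta$ is a probability density. By Ladyzhenskaya's inequality,

$$
\frac d{d\theta}\|p\|_2^2\le-2\|\nabla p\|_2^2+\int|f|p^2\le-\|\nabla p\|_2^2+CD\|p\|_2^2 .
$$

Nash's inequality $\|p\|_2^4\le C\|p\|_{H^1}^2$ then gives $\|p_\theta\|_2\le C\theta^{-1/2}$ for $\theta\le1$. Testing (4.20) against $p$ and using calmness, we get

$$
z_{t_\epsilon}(x)\le C\|z_{t_1}\|_2+C\int_0^1\theta^{-1/2}\sqrt{D(t_\epsilon-\theta)}\,d\theta\le C .
$$

So $u_{t_\epsilon}\ge c$. At time $t_\epsilon$, the function $\mu=\log u-h+V$ therefore satisfies

$$\|\nabla\mu\|_2^2\le C\int\frac{|j|^2}u\le C,\qquad\int\mu\ge-C.$$

Its mean over any ball of small radius $\ell$ is thus at least $-C\sqrt{\log(1/\ell)}$.

Take $\ell=\Lambda\lambda_1$, with $\Lambda$ fixed so large that $N_\ell(y_1)\ge6\pi$. On $B(y_1,\ell)$ we have $h\ge3\log(1/\ell)-C$, by (4.1) and (4.3). By Jensen's inequality, the mean of $\log u$ over this ball is at most $2\log(1/\ell)+C$. So the mean of $\mu$ is at most $-\log(1/\ell)+C$. This is a contradiction.

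**Step 5: conclusion.** We have shown that $\sum_im_i=M$. If no $m_i$ equals $8\pi$, then every $\lambda_i$ equals $\epsilon$. Lemma 4.3(a) gives $|y_i-y_{i'}|\ge cL^{-1/2}$. Lemma 4.4(a) and the bound $\|w\|\le C$ give $E\le\mathcal H(y)+o(L)$. Hence the states are aggregated, and Theorem 3.1 applies from time $t_\epsilon$. ∎

*Proof of Corollary 3.3.* For these masses, alternative (ii) means a single supercritical cluster. In that case $E(t_\epsilon)\to-\infty$.

Fix $s>0$, and choose calm times $t_\epsilon\in[Ls/2,Ls]$. Suppose that (i) holds. Then $E(t_\epsilon)\ge-C$, so $\int_0^{t_\epsilon}D_0\le C$. There are therefore earlier calm times at which $D_0\to0$, and (i) holds at those times too.

At these earlier times, $\sqrt u$ is bounded in $H^1$ by Lemma 4.2. Also $j\to0$ in $L^1$ and $w\to0$ in $H^2$. A subsequence thus converges, together with its energy, to a smooth steady state of mass $M$. That energy is at most $\lim E^\epsilon(0)$, contrary to the hypothesis.

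So (ii) holds. Letting $s\downarrow0$ along a diagonal subsequence completes the proof. ∎
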